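\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bi}{\bar\iota}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Finite depth subfactors of index exactly 6}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the finite depth subfactor planar algebras of index 6 with no intermediate subfactor. There are eight, and each comes from a subgroup subfactor. The proof uses a bound valid at every integer index: a finite depth subfactor of integer index at least 4 is at most 5-supertransitive.
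\end{abstract}

\section{Introduction}

This article carries the classification of finite depth subfactors at integer index from 5 to 6. Standard invariants of index less than 5 are surveyed in \cite{JMS}. Izumi, Morrison, Penneys, Peters and Snyder \cite{IMPPS} showed that the finite depth examples of index exactly 5 are all subgroup subfactors, and Afzaly, Morrison and Penneys \cite{AMP} completed the classification up to index $5\frac14$. At index 6 there are infinitely many examples with an intermediate subfactor \cite{BH}. The last paragraph of \cite{IMPPS} raises the possibility that the remaining examples are subgroup subfactors. Liu, Morrison and Penneys \cite{LMP} proved that they are 2-supertransitive. We confirm this possibility in finite depth.

\begin{thm}\label{main}
There are exactly eight standard invariants of finite depth subfactors of index $6$ with no proper intermediate subfactor. They are those of the subgroup subfactors
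\[
D_{10}\subset PSL_2(5),\qquad F_{20}\subset PGL_2(5),\qquad A_5\subset A_6,\qquad S_5\subset S_6
\]
and of their duals. Here $F_{20}=\Z_5\rtimes\Z_4$.
\end{thm}

Earlier classifications enumerate graphs together with all their translates, and this is far out of reach at index 6. We bound the supertransitivity first. The next theorem answers \cite[Question 2]{AMP} for finite depth and integer index.

\begin{thm}\label{super}
No finite depth subfactor of integer index at least $4$ is $6$-supertransitive.
\end{thm}

The $E_8^{(1)}$ subfactor of index 4 is 5-supertransitive, so the bound is attained. Combined with a theorem of McCarthy \cite{Mc}, it settles the finite case of the maximality conjecture of Banica and Bichon.

\begin{cor}\label{qperm}
For no $n$ is there a finite quantum group strictly between $S_n$ and $S_n^+$.
\end{cor}

Existence in Theorem \ref{main} is clear, since the four groups act 2-transitively on six points. The even parts have dimensions $60,120,360,720$, and in each case the two even parts have different lists of dimensions of simple objects, so the eight invariants are distinct.

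Section \ref{sec:unique} shows that four kinds of principal graph force a subgroup subfactor. It uses the index 5 theorem and follows the strategy of Izumi's Goldman-type theorems \cite{Iz}, which characterise the first three examples by their full principal graphs. Section \ref{sec:enum} proves Theorem \ref{super} and then shows, by hand, that no other graphs occur. Bounds on traces of totally positive algebraic integers were applied to weakly integral modular categories by Gelaki, Naidu and Nikshych \cite{GNN}, following a classical argument for group characters. Galois symmetry of integral fusion categories is studied in \cite{Bu}. Our local obstructions are forms of the connection and rotation obstructions of \cite{Jo,Sn,Pe,AMP}.

\paragraph{Conventions.}
Throughout, $N\subset M$ has finite depth, planar algebra $\cP$ and principal graphs $\Gamma_\pm$, and $\iota={}_NM_M$. Juxtaposition is fusion, $\ip XY=\dim\operatorname{Hom}(X,Y)$ and $\|X\|^2=\ip XX$. We write $f_j$ for the Jones--Wenzl object on $j$ strands, of dimension $[j+1]$, and $\rho=f_2$. The subfactor is $k$-supertransitive if $f_1,\dots,f_k$ are simple. We identify the odd vertices of the two graphs. Thus an odd vertex $z$ is an $N$--$M$ bimodule, and its neighbours are the summands of $z\bi$ in $\Gamma_+$ and of $\bi z$ in $\Gamma_-$.

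If the index is an integer, so is the dimension of each even vertex. Indeed, the powers of $\iota\bi$ have integer dimension, and no Galois conjugate of a dimension exceeds it in modulus. At index 6 the subfactor is irreducible, because $\sqrt6$ is not a sum of two or more square roots of allowed indices. For odd $z$, both $\sqrt6\,d(z)$ and $d(z)^2$ are then integers, so $d(z)\in\sqrt6\,\Z$. We define the \emph{weight} by $|X|=d(X)$ for even $X$ and $|z|=d(z)/\sqrt6$ for odd $z$. Weights are positive integers, and in each graph
\begin{equation}\label{PF}
|X|=\sum_{z\sim X}|z|,\qquad 6|z|=\sum_{X\sim z}|X|.
\end{equation}
The weights of $f_0,\dots,f_7$ are $1,1,5,4,19,15,71,56$.

\section{Uniqueness of examples at index 6}\label{sec:unique}

We need the main theorem of \cite{IMPPS} in the following form. Let $B$ be an irreducible finite depth Q-system of dimension 5, generating a category $\cH$. Then $\dim\cH=|H|$, where $(H,K)$ is one of
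\[
(\Z_5,1),\quad(D_{10},\Z_2),\quad(F_{20},\Z_4),\quad(A_5,A_4),\quad(S_5,S_4).
\]
Either $\cH=\Rep(H)$ and $B$ is the algebra of functions on $H/K$, or $B$ is dual to one of the last two examples. In the dual cases $B=1+L$, and the summands of $L^2-1-L$ have dimensions $3,4,4$ or $3,8$.

\begin{prop}\label{recog}
Suppose the index is $6$ and $\Gamma_+$ has one of the following forms.
\begin{itemize}
\item[(a)] It is the star with five arms of length $2$.
\item[(b)] It is $2$-supertransitive with two vertices of weight $2$ at depth $3$. Each is joined to its own leaf of weight $2$ and to a common vertex of weight $5$, which begins a path with weights $5,1,1$.
\item[(c)] It is $3$-supertransitive and the weights at depth $4$ are $4,5,5,5$.
\item[(d)] It is $3$-supertransitive and the weights at depth $4$ are $4,15$. The rotation by two strands fixes the low weight vector in $\cP_4$, and the depth $5$ part $Z$ of $f_5$ has a subobject of weight $5$.
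\end{itemize}
Then $N\subset M$ has the standard invariant of $R\rtimes H\subset R\rtimes G$, where $G$ is $2$-transitive on the six points of $G/H$.
\end{prop}

\begin{proof}
Let $B$ be the sum of the summands of $\rho^2$ of weight less than 5. In every case $B$ is multiplicity free, $|B|=5$ and $B\iota=\rho\iota$. Multiplying by $\bi$ gives
\begin{equation}\label{Brho}
B\rho=\rho+\rho^2-B.
\end{equation}
The right side is self-conjugate, so $B\rho=\rho B$, and its summands have weight at least 5.

\emph{Step 1: $B$ is a sub-Q-system of $\rho\bar\rho$, it generates $\cH=\Rep(H)$ with $B$ the functions on $H/K$, and no other summand of $\rho^2$ lies in $\cH$.}

In cases (a)--(c) the graph is determined by \eqref{PF}. Each even vertex is either $g\rho$ with $g$ invertible, or is \emph{small}, meaning invertible or a summand of $B$. If $X$ is small, then by \eqref{Brho} all summands of $X\rho$ have weight 5. So for small $X,X'$ we have $\ip{XX'}{g\rho}=\ip{X'}{\bar Xg\rho}=0$. The small objects therefore form a subcategory, of dimension at most 20. Its intersection $B$ with $\rho\bar\rho$ is a sub-Q-system \cite[Corollary 3.10]{ILP}, and the index 5 theorem gives the claim.

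In case (d), the algebra $\operatorname{End}(\rho^2)$ is spanned by Temperley--Lieb elements and the low weight vector. Its multiplication, trace and rotation are determined by the hypotheses. They are thus the same as for $S_5\subset S_6$, which satisfies (d) by Proposition \ref{two} below. In that example the projection onto $B$ is a biprojection, coming from the two-point stabiliser. So it is a biprojection here, and $B$ is a sub-Q-system \cite{Bi}.

Write $B=1+L$ and let $X$ be the vertex of weight 15. Since $\dim\cH\le120$, the category $\cH$ contains neither $X$ nor, consequently, $\rho$. Hence $Y\iota$ is simple for every simple $Y\in\cH$. From $L\iota=f_3$ and $L\rho=\rho+X$ we get $L^2\iota=\iota+f_3+Z$. In a dual case the summands of $Z$ would then have weights $3,4,4$ or $3,8$, and $Z$ would have no subobject of weight 5. This proves the claim.

\emph{Step 2: passing to a smaller factor.}
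After amplification we obtain factors $R\subset P\subset N$ with $P=R\rtimes K$ and $N=R\rtimes H$. Put $\kappa_1={}_NN_P$, $\lambda={}_PP_R$ and $\kappa=\kappa_1\lambda$. Then $\kappa_1\bar\kappa_1=B$, and $\bar\kappa\kappa=\sum_{h\in H}\alpha_h$ with each $\alpha_h$ invertible. Also $\kappa\bar\kappa=W$ is the regular object of $\cH$.

By Step 1, $\rho=\kappa_1\nu$ with $d(\nu)^2=5$. The sub-Q-system $\bar\nu\nu$ of $\bar\rho\rho$ must also be $B$, the only subobject of dimension 5 containing $1$. So $\rho=\kappa_1\theta\bar\kappa_1$ with $\theta$ invertible.

Since $W=|H|\lim_n(B/5)^n$ in the real fusion ring, $W$ commutes with $\rho$. Therefore $V=\bar\kappa\rho\kappa$ satisfies
\[
\|V\|^2=\ip{W\rho}{\rho W}=|H|\ip W{\rho^2}=5|H|=d(V).
\]
If $y,y'$ are simple summands of $V$, then $\kappa y\bar\kappa$ and $\kappa y'\bar\kappa$ both contain $\rho$, so $y'=\alpha_hy\alpha_{h'}$ for some $h,h'$. The summands thus share a dimension $m$ and a multiplicity. The displayed equality shows that the multiplicity is $m$ and that there are $5|H|/m^2$ distinct summands. Moreover $V$ contains $\bar\lambda\theta\lambda$, of dimension $|K|$. So $m$ divides $|K|$, which divides 24, and $m^2$ divides $25|K|$. Hence $m\le2$.

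\emph{Step 3: $m=1$.}
Suppose $m=2$, and let $J=\{h:y\alpha_h\cong y\}$ for a summand $y$. Then $|J|\le4$. The number of right $H$-orbits of summands is $5|J|/4$, so $|J|=4$ and $\bar yy=\sum_{h\in J}\alpha_h$. Every conjugate of $J$ occurs as a right stabiliser, and as a left stabiliser since $V=\bar V$. In $F_{20}$, $A_5$ and $S_5$, each subgroup of order 4 meets one of its conjugates trivially. We can therefore choose $y'$ with $\|yy'\|^2=\ip{\bar yy}{y'\bar y'}=1$, so that $yy'$ is simple of dimension 4. But $yy'\subset V^2=|H|\,\bar\kappa\rho^2\kappa$, and $\rho^2\subset B+B\rho$. So every summand of $V^2$ lies in $\bar\kappa\kappa$ or $V$, and has dimension at most 2. This is a contradiction.

Thus ${}_RM_R=\bar\kappa\kappa+V$ is a sum of $6|H|$ distinct invertible bimodules. So $M$ is a crossed product of $R$ by a group $G\supset H$. The action on $G/H$ is 2-transitive because $\rho$ is simple.
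\end{proof}

The 2-transitive groups of degree 6 are the four in Theorem \ref{main}. In particular (a) never occurs. It remains to show that one of $\Gamma_\pm$ always has one of the forms (a)--(d).

\section{Enumerating graph pairs}\label{sec:enum}

\subsection{Notation and obstructions}

In this subsection the index is 6, and $k\ge2$ is the exact supertransitivity, so $f_k$ is simple and $f_{k+1}$ is not. A \emph{child} of a vertex is a neighbour of greater depth. A vertex is \emph{shared} if it has at least two edges to smaller depth. For odd $k$, the number of such edges at a vertex of depth $k+2$ is its multiplicity in $f_{k+2}$, and so is the same in both graphs. An unshared vertex of depth $k+2$ then has one parent in each graph, and we call these its \emph{ends}. We often name a vertex by its weight.

\medskip\noindent\textbf{(G) Gaps.}
\emph{If some of the edges at an even vertex $X$ lead to total weight $e$, then $|X|=e$, $|X|=\frac65e$ or $|X|\ge\frac54e$. If some of the edges at an odd vertex $z$, in one graph, lead to total weight $d$, then $d=6|z|$, $d=5|z|$ or $d\le\frac{24}5|z|$.}

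By \eqref{PF}, adjacent vertices satisfy $|z|\le|X|\le6|z|$. Applying this to their remaining neighbours shows that $|X|=|z|$ or $|X|\ge\frac65|z|$, and that $|X|=6|z|$ or $|X|\le5|z|$. Applying these to the remaining neighbours once more gives (G).

\medskip\noindent\textbf{Cells.}
Let $v$ be simple, and let $a\subset v\iota$ and $b\subset\iota v$ be simple summands of multiplicity one, where $\iota$ stands for $\iota$ or $\bi$ as appropriate. Taking partial traces shows that the product of the projections of $\iota v\iota$ onto $\iota a$ and $b\iota$ has trace $d(a)d(b)/d(v)$. We call this the \emph{mass} of the cell. It is a sum of nonnegative contributions from the common simple summands $u$ of $\iota a$ and $b\iota$. The contribution is at most $d(u)$ if $u$ occurs once in $\iota a$ or once in $b\iota$. It equals $d(u)$ if $u$ occurs once in $\iota v\iota$. We use two special cases.

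\medskip\noindent\textbf{(C)}
\emph{Let $p$ be even, with simple edges $z\sim p$ and $z'\sim\bar p$. The cell $(z,z')$ of $p$ has mass $6|z||z'|/|p|$. It is carried by the vertices $u$ of the other graph with $u\sim z$ and $\bar u\sim z'$; in particular such a $u$ exists. If $u$ has only one edge to the neighbours of $p$, it contributes exactly $|u|$.}

\medskip\noindent\textbf{(E)}
\emph{For odd $k$, the unshared vertices with ends $p,\hat p$ have total weight at most $|p||\hat p|/(6|f_k|)$. For even $k$, and $y,y'$ at depth $k+1$, the unshared children of $y$ whose duals are children of $y'$ have total weight at most $6|y||y'|/|f_k|$.}

This is the case $v=f_k$. The denominator is 24 for $k=3$ and 90 for $k=5$. We have $d-4>d^2/24$ for $6\le d\le18$, and $d-15>d^2/90$ for $20\le d\le70$, which gives the following.

\medskip\noindent\textbf{(H)}
\emph{Suppose $k=3$ or $5$ and no vertex of depth $k+2$ is shared. Let $p$ be a heaviest vertex of depth $k+1$ in the two graphs, and suppose $|p|\ge6$ or $|p|\ge20$ respectively. Then the children of $p$ do not all have the same other end.}

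\medskip\noindent\textbf{(I) Invertibles.}
\emph{An even vertex $g$ of weight $1$ acts as a graph automorphism taking $\star$ to $g$. If a group of such vertices fixes an even vertex $X$, its order divides $|X|^2$.}

Indeed, the group gives an intermediate subfactor of the subfactor defined by $X$, and finite depth indices are algebraic integers.

\medskip\noindent\textbf{(S) Stability.}
Suppose that $j>k$, and that in both graphs no vertex of depth $j$ has two children and no vertex of depth $j+1$ is shared. Then the same holds at all greater depths \cite[Theorem 4.5]{Po}, \cite[Theorem 1.3]{BP}. So each vertex of depth $j+1$ begins a path ending in a leaf, and its dimension is $[m]/[m+1]$ times that of its parent, for some $m$. Hence \emph{its weight is less than $3-\sqrt3=1.267\ldots$ times that of its parent if it is even, and less than $0.22$ times if it is odd.}

\medskip
The last obstruction is a version of the chirality formulas in \cite{Jo,Sn,Pe}.

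\begin{lem}\label{chir}
Let $n=k+1$. Suppose $f_n$ is a sum of two distinct simple objects in each shading, with dimensions $a,b$ and $\hat a,\hat b$. Let $p,\hat p$ be those of dimensions $a,\hat a$. Let $T$ be the total contribution of vertices of depth $n+1$ to the cell $(p,\hat p)$ of $f_k$. Then
\[
[n+1]^2\,T=[n+2]\,a\hat a-[n]\,b\hat b-(\sigma+\bar\sigma)\sqrt{ab\hat a\hat b},
\]
where $\sigma^2$ is the rotational eigenvalue of the low weight vector in $\cP_n$. If $n$ is even and $a\ne b$, then $\sigma^n=1$.
\end{lem}

\begin{proof}
As projections, $p=(af_n+\sqrt{ab}\,S)/[n+1]$, where $S=S^*$ has low weight and $\Tr S^2=[n+1]$. Write $\hat p$ in the same way. Let $\mathcal F$ be the rotation by one strand. Then $\mathcal FS=\sigma\hat S$ and $\mathcal F\hat S=\sigma S$ for a root of unity $\sigma$, and $\Tr(\mathcal F(f_n)f_n)=\pm[n+1]/[n]$. If $n$ is even and $a\ne b$, then $p$ is self-dual, so $\sigma^n=1$.

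The copies of $f_k$ in $p\iota$ and $\iota\hat p$ are the ranges of $U=(p\otimes1)(f_k\otimes\cup)$ and $\hat U=(1\otimes\hat p)(\cup\otimes f_k)$. We have $U^*U=\frac a{[n]}f_k$, $\hat U^*\hat U=\frac{\hat a}{[n]}f_k$ and $|\Tr(\hat U^*U)|=|\Tr(\mathcal F(p)\hat p)|$. So $f_k$ contributes
\[
\frac{[n]}{a\hat a}\,|\Tr(\mathcal F(p)\hat p)|^2=\frac1{[n][n+1]^2}\Bigl|\pm\sqrt{a\hat a}+\sigma[n]\sqrt{b\hat b}\Bigr|^2 .
\]
Subtract this from the mass $a\hat a/[n]$, absorb the sign into $\sigma$, and use $[n+1]^2-1=[n][n+2]$.
\end{proof}

Suppose that, in one of the graphs, no vertex of depth $n+1$ is adjacent to both vertices of depth $n$. Then one of the two projections is central on the depth $n+1$ part, so $T$ is a sum of dimensions of children of $p$.

\subsection{Bounding the supertransitivity}

Here the index is any integer at least 4. Let $x=\iota\bi$, and let $\mu$ be the spectral measure of multiplication by $x$ on the fusion ring, at the vector $1$. So $\int Q\,d\mu=\ip{Q(x)}1$ for polynomials $Q$. The measure is supported on finitely many totally nonnegative algebraic integers, one of which is the index.

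For $\delta\ge0$, the mass $\mu\{\delta^2\}$ is the maximum of $1/\|v_{\rm even}\|^2$ over the $\delta$-eigenvectors $v$ of $\Gamma_+$ with $v(\star)=1$, or zero if there are none. If $\delta>0$, then $\|v_{\rm even}\|=\|v_{\rm odd}\|$.

\begin{lem}\label{galois}
The masses of $\mu$ are rational, and Galois conjugate points have equal mass.
\end{lem}

\begin{proof}
We have $\ip X1=\sum_E\Tr_E(X)/c_E$, where $E$ runs over the irreducible representations of the fusion ring and the $c_E$ are the formal codegrees. By \cite[Theorem 2.13]{Os}, the global dimension divided by $c_E$ is the dimension of an object of the centre. All dimensions are integers, so $c_E$ is rational. A Galois automorphism $\gamma$ therefore satisfies $c_{\gamma E}=\gamma(c_E)=c_E$. It also carries the eigenvalues of $x$ on $E$ to those on $\gamma E$.
\end{proof}

So $\mu$ is a convex combination of uniform measures on Galois orbits. Let $\phi=(1+\sqrt5)/2$. By Smyth's theorem \cite{Sm}, the mean of the conjugates of a totally nonnegative algebraic integer is at least $5/3$, unless the integer is $0$, $1$ or $\phi^{\pm2}$. In those cases the mean is $0$, $1$ or $3/2$.

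\begin{proof}[Proof of Theorem \ref{super}]
Let $Q=(x-2)(x^2-4x+1)=f_6-f_4$. If $f_1,\dots,f_6$ are simple, then $\int(2x+Q^2)\,d\mu=2+2=4$. The function $2x+Q^2$ equals 4 at $x=0$ and 6 at $x=1$. On any other orbit $x$ has mean at least $3/2$. There $Q^2$ has mean at least 1 unless $Q=0$, in which case $x$ has mean 2. So $2x+Q^2$ has mean at least 4 on every orbit. It exceeds 4 at the index, which has positive mass. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qperm}]
We may assume $n\ge4$. Let $S_n\subsetneq\mathbb G\subsetneq S_n^+$. McCarthy's theorem \cite[Theorem C]{Mc}, whose proof is computer assisted, says that $\mathbb G$ and $S_n^+$ have the same invariant vectors in $(\mathbb C^n)^{\otimes j}$ for $j\le6$. So the Q-system $\mathbb C^n\in\Rep(\mathbb G)$ gives a 6-supertransitive subfactor of index $n$. It has finite depth if $\mathbb G$ is finite.
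\end{proof}

We need one more inequality of the same kind.

\begin{lem}\label{atoms}
If the subfactor is $4$-supertransitive, then $4\mu\{1\}+2\mu\{\phi^2\}\ge1+2\mu\{0\}$.
\end{lem}

\begin{proof}
Let $G=(x-2)^2=(f_2-1)^2$ and $G'=(x^2-4x+2)^2=(f_4-f_2)^2$. Then $\Psi=3x+2G+G'$ has integral $3+4+2=9$. By Smyth's theorem, $\Psi$ has mean at least 10 on an orbit unless one of $x,G,G'$ lies in $\{0,1,\phi^{\pm2}\}$. The exceptional orbits, with the mean of $\Psi$, are
\[
\begin{array}{c|ccccccccc}
x&0&1&\phi^{\pm2}&2&3&\frac{5\pm\sqrt5}2&2\pm\sqrt2&2\pm\sqrt3&2\pm\sqrt{(5\pm\sqrt5)/2}\\\hline
\Psi&12&6&9&10&12&12&10&13&25/2
\end{array}
\]
Hence $9\ge10+2\mu\{0\}-4\mu\{1\}-2\mu\{\phi^2\}$.
\end{proof}

\subsection{Enumerating graph pairs}

From now on the index is 6 and there is no intermediate subfactor. By the main theorem of \cite{LMP} and Theorem \ref{super}, we have $2\le k\le5$.

\begin{prop}\label{k2}
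If $k=2$, one of the graphs has form (a) or (b).
\end{prop}

\begin{proof}
The weights at depth 3 sum to 4. Each vertex of weight 1 has an invertible child that fixes $\rho$. By (I), if there is one such vertex then there are four, and we have (a). A vertex of weight 2 joined to $\rho$ by a double edge has a leaf $t$ of weight 2 as its only child. The even vertices are then $1,\rho,t$, and $\bar tt-1$ cannot have weight 3.

So there are two vertices $y_1,y_2$ of weight 2. In a given graph let $U_i$ be the sum of the children of $y_i$. Then $|U_i|=7$ and $\rho^2=1+2\rho+U_1+U_2$. A shared child is adjacent to both $y_i$ and has weight $4$, $5$ or $7$.

\emph{There is a shared child in each graph.} Suppose not. By (E), the summands of $U_i$ with dual in $U_j$ have total weight at most $24/5$. So $U_i=a_i+b_i$, where $a_i$ is simple of weight 3, and either both $a_i$ are self-dual and $\bar b_1=b_2$, or $\bar a_1=a_2$.

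We have $a_i\iota=y_i+z_i$ with $|z_i|=1$. Hence $\bar a_ia_i=1+\rho+c_i$ with $|c_i|=3$. Also $a_i\rho=\rho+b_i+z_i\bi$, and $z_i\bi$ properly contains $a_i$. Therefore
\[
4\le\|a_i\rho\|^2=\ip{\bar a_ia_i}{\rho^2}=3+\ip{c_i}{U_1+U_2}\le4.
\]
It follows that both $b_i$ are simple and that $c_i\in\{a_1,a_2\}$. Since $c_i$ is self-dual, so are both $a_i$, and $\bar b_1=b_2$. If $c_i=a_i$, then $\rho$ is a polynomial in $a_i$. So $a_i\rho$ is self-conjugate, which forces $\bar b_i=b_i$, a contradiction. Thus $a_1^2=1+\rho+a_2$ and $a_2^2=1+\rho+a_1$. Now $\|a_1a_2\|^2=2$, but $a_1a_2$ has weight 9 and contains both $a_1$ and $a_2$. This is impossible.

If a shared child has weight 5, we have (b). Suppose it has weight 4 in one graph. It is then a leaf, and each $y_i$ has one further child of weight 3. Let $a$ be one of these, with child $z$ of weight 1, and let $\bar a\sim y_j$. The cell $(z,y_j)$ of $a$ has mass 4. It is carried by vertices of the other graph at depth 4 that are adjacent to $z$, and so have weight at most 6. If the shared child there has weight 7, there are no such vertices. If it has weight 4, there is at most one, of weight 3. So it has weight 5.

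Finally, if both shared children have weight 7, each has a single child of weight 3, contrary to (S).
\end{proof}

For $k=3$ or $5$, the weights at depth $k+1$ are at least $|f_k|$ and sum to $|f_{k+1}|$. A multiple edge from $f_k$ would leave a nonzero remainder smaller than $|f_k|$, so these edges are simple. The number $r$ of vertices at depth $k+1$ is determined by $\dim\cP_{k+1}$. It is therefore the same in both graphs, and $r\le4$. When $k=5$, (G) excludes the weights 16 and 17.

\begin{prop}\label{two}
Suppose $r=2$. If $k=3$, one of the graphs has form (d). If $k=5$, the weights at depth $6$ are $(15,56)$ in one graph and $(35,36)$ in the other, and no vertex of depth $7$ is shared.
\end{prop}

\begin{proof}
Let $(t,s)=(|f_k|,|f_{k+1}|)$, which is $(4,19)$ or $(15,71)$. Let the weights be $a<b$ in one graph and $\hat a<\hat b$ in the other.

Suppose a vertex $z$ of depth $k+2$ and weight $e$ is adjacent to both $a$ and $b$. By (G), $e\ge5s/24$, so $e\ge t$. Its two edges are simple, since $2t+3e>s$. As $b>t+e$ and $\frac{12}5(t+e)>s$, (G) gives $a=t+e$ and $b\ge\frac54a$. So $(a,b)$ is $(8,11)$, $(30,41)$ or $(31,40)$.

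In the first two cases $z$ begins a path with weights $4,5,1,1$ or $15,19,4,5,1,1$. The invertible vertex at its end takes $f_k$ to $z$, and so fixes both $a$ and $b$. These weights are coprime, contradicting (I). If the third case holds in both graphs, then in each the vertices of depth 7 have weights 16 and 9, with single children of weights 25 and 14. This contradicts (S).

So in some graph there is no such $z$, and in Lemma \ref{chir} the number $T/\sqrt6$ is an integer. The lemma reads
\[
s^2\,T/\sqrt6=|f_{k+2}|\,a\hat a-t\,b\hat b-(\sigma+\bar\sigma)\sqrt{ab\hat a\hat b/6},
\]
where $\sigma^{k+1}=1$, so that $\sigma+\bar\sigma\in\Z$. If $\sigma+\bar\sigma=0$, then $k=3$, and reducing modulo 19 gives $11a\hat a\equiv0$, which is false. Hence $6ab\hat a\hat b$ is a square, and $\sigma=\pm1$ if $k=3$. In particular $a\ne\hat a$.

Remove the square factors and the primes 2 and 3 from $ab$. For $k=3$ and $a=4,\dots,9$ this leaves $5,35,13,7,11,5$. So $\{a,\hat a\}=\{4,9\}$. The children of 9 have total weight 5, and we have (d). For $k=5$ and $a=15,18,19,\dots,35$ it leaves
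\[
35,\,53,\,247,\,85,\,7,\,11,\,23,\,47,\,23,\,65,\,11,\,301,\,203,\,205,\,155,\,13,\,209,\,629,\,35.
\]
So $\{a,\hat a\}$ is $\{15,35\}$, $\{22,27\}$ or $\{23,25\}$. In the second case the child of 22 has weight 7 and other end 27 or 44. In the third the child of 23 has weight 8 and other end 25 or 46. All four possibilities violate (G). In the first case, 35 and 36 have no common child by the argument above. They have no multiple edge to a child either, since that would need weight at least 45.
\end{proof}

\begin{prop}\label{k3}
If $k=3$ and $r\ge3$, one of the graphs has form (c).
\end{prop}

\begin{proof}
By (G), a shared vertex of depth 5 occurs only in two ways. The weights at depth 4 are $(6,6,7)$ in both graphs, with a shared vertex of weight 2, or $(5,7,7)$ in both, with a shared vertex of weight 3. In the first case the child of 7 violates (E). In the second the shared vertex has a single child of weight 4, violating (S). So no vertex of depth 5 is shared.

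For an even vertex $t$ we have
\[
\|t\iota\|^2=1+\ip{\bar tt}\rho,\qquad\|t\rho\|^2=\|t\iota\|^2+\ip{\bar tt}{f_4},
\]
and the summands of $f_4$ have weight at least 4. So $t\iota$ and $t\rho$ are simple if $|t|=2$. If $|t|=3$ and $t\iota$ is reducible, then $\|t\iota\|^2=\|t\rho\|^2=2$. But then $t\iota=z+y$ with $|z|=2$ and $|y|=1$, and $t\rho=(z\bi-t)+y\bi$ has at least three summands, a contradiction.

Thus an odd vertex of weight 2 has no neighbour of weight 3. If it has a neighbour of weight 2, its only other neighbour in that graph has weight 10. At depth 5, such a vertex therefore cannot have an end 9, and next to an end 6 or 8 it has a single child, of weight 6 or 4 respectively.

Let $p$ be a heaviest vertex of depth 4. If $|p|\le5$ we have (c). Otherwise we apply (H), noting that two ends in the same graph have total weight at most 15. By (G) and the last paragraph, the possibilities are as follows.
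\begin{itemize}
\item $|p|=11$ with children $3,4$, or $|p|=10$ with children $2,4$ or $3,3$. By (E) the other ends have total weight at least 16.
\item $|p|=10$ with children $2,2,2$. The weights at depth 5 are then $1,2,2,2$. If two children of $p$ have the same other end, (E) makes its weight 10, and it is the end of all three, contrary to (H). Otherwise the ends are $6,6,7$, and 7 has a child of weight 1, contrary to (G).
\item $|p|=8$ with children $2,2$. No vertex has weight 7, since by (E) its child would need an end of weight 11. So both graphs have weights $(5,6,8)$. In the other graph the children of $p$ have neighbours $6,6$ and $8,4$, contradicting (C).
\item $|p|=6$ with children $1,1$. Then $r=4$. Unless we have (c), both graphs have weights $(4,4,5,6)$. In the other graph the children of $p$ have neighbours $6$ and $5,1$, contradicting (C).\qedhere
\end{itemize}
\end{proof}

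\subsection{Eliminating non-principal graphs}

It remains to exclude $k=4$ and $k=5$.

\begin{prop}
We have $k\ne4$.
\end{prop}

\begin{proof}
The weights at depth 5 are at least 4 and sum to 15. A double edge would need weight 7 and leave 1, so the edges are simple. A vertex of weight 4 begins a path $4,5,1,1$, whose end is an invertible fixing $f_4$. The stabiliser of $f_4$ acts freely on the orbit of $f_3$, which consists of at most four neighbours of $f_4$. So its order is 2, 3 or 4, contrary to (I). The weights are therefore $(5,10)$, $(6,9)$, $(7,8)$ or $(5,5,5)$.

For two weights $e<e'$, Lemma \ref{chir} gives
\[
225\,T=71e^2-19e'^2-(\sigma+\bar\sigma)ee'.
\]
For $(5,10)$ this is negative. In the other two cases a shared child of $e$ would have weight $15$ or at least $18$ if adjacent to both vertices, and at least $2e$ if joined to $e$ by a double edge. Each choice is too heavy or leaves a remainder forbidden by (G). So $T$ is a sum of weights of children of $e$. For $(6,9)$ we find $4<T\le5$, while these children have weight at least 6. For $(7,8)$ we find $9<T<11$. Then $T=10$ and $\sigma+\bar\sigma=13/56$, which is not an algebraic integer.

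For $(5,5,5)$, the children of each vertex have total weight 11 and are unshared by (G). By (E) they have weight at most $150/19$, so they are 5 and 6. This determines the graph: each 5 at depth 6 is a leaf, and each 6 has a leaf as its only child. A $\phi$-eigenvector has values $1,\phi,0$ at depths $0,2,4$, and its values $v_i$ at depth 5 sum to $-1$. At depth 6 its values are $v_i/\phi$ and $v_i$. Hence
\[
\mu\{\phi^2\}^{-1}=1+\phi^2+\tfrac13(1+\phi^{-2})=\tfrac13(10+\sqrt5),
\]
contradicting Lemma \ref{galois}.
\end{proof}

\begin{prop}
If $k=5$, then $r\ne2$.
\end{prop}

\begin{proof}
By Proposition \ref{two} we may suppose that the weights at depth 6 are $(15,56)$ in $\Gamma_+$ and $(35,36)$ in $\Gamma_-$. Children of 56 have weight at least 12. So there are just two vertices $z,z'$ at depth 7, with weights 20 and 21 and parents 35 and 36 in $\Gamma_-$.

Let $Y,Y'$ be the sums of their children in $\Gamma_+$, of weights $64,70$. Let $V,V'$ be the corresponding sums in $\Gamma_-$, of weights $85,90$. Since $\iota p\bi$ is self-conjugate for $p=35$ and $p=36$, so are $Y$ and $Y'$. Decomposing $\iota\bar z\iota$ and $\iota\bar z'\iota$ in two ways gives
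\begin{equation}\label{assoc}
\|Y\|^2=\ip V{\bar V},\qquad\|Y'\|^2=\ip{V'}{\bar V'},\qquad1+\ip Y{Y'}=\ip{V'}{\bar V}.
\end{equation}
It also shows that $Y\iota$ and $\iota\bar V$ have the same depth 9 part, as do $Y'\iota$ and $\iota\bar V'$. Let $D$ be the depth 9 part of $(Y+Y')\iota$, and put $n=\|Y\|^2$ and $n'=\|Y'\|^2$.

\emph{Claim: $\ip Y{Y'}=0$, and either $(n,n')=(1,1)$ and $\|D\|^2=4$, or $(n,n')=(2,1)$ and $\|D\|^2\le5$, or $(n,n')=(2,2)$ and $\|D\|^2\le8$.}

By (G), summands of $V$ have weight $20$, $24$ or at least $25$, and summands of $V'$ have weight $21$ or at least $27$. A common summand has weight $41$ or at least $52$. It follows that $V$ and $V'$ are multiplicity free and have at most one common summand. The cell $(z,z')$ of 56 has mass 45.

Suppose there is no common summand. The summands of $V$ with dual in $V'$ have total weight 45, and each has weight at least 27. So there is exactly one, say $u$. Then $V'=\bar u+u'$ with $u'$ simple of weight 45, and $V-u$ is either simple or a sum of two leaves of weight 20. By \eqref{assoc}, $\ip Y{Y'}=0$, $n'=1$ and $n\le2$.

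The children of $Y'$ have weight at least 14, so $u$ and $u'$ have single children, of weights 25 and 24. If $n=1$, then likewise $\bar u$ and $V-u$ have single children, of weights 24 and 20. By (G) no vertex of weight 24 is adjacent to both $Y$ and $Y'$, so $\|D\|^2=4$. If $n=2$, then $\bar u$ has either one child or two children of weight at most 15, so $\|D\|^2\le5$.

Now suppose there is a common summand $s$. It is the only shared vertex of depth 8 in $\Gamma_-$, so it is self-dual. If $|s|=41$, another summand of $V$ must contribute to the cell. It has weight at least 27, hence 44, and its dual leaves a remainder of 5 in $V'$, which is impossible. So $52\le|s|\le61$, and $u=V-s$ and $u'=V'-s$ are simple. They have different weights and so are self-dual. Thus $\ip Y{Y'}=0$ and $n=n'=2$.

By (G), $s$ has one child and each of $u,u'$ has at most two, all joined by simple edges. A common child of two of $s,u,u'$ would have weight at least 15, which is too large. Hence $\|D\|^2\le4+2+2$. This proves the claim.

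Let $v$ be a $\delta$-eigenvector of $\Gamma_+$ with $v(\star)=1$, extended additively to objects. Put $\alpha=v(z)$ and $\alpha'=v(z')$. The eigenvector equations give
\[
\begin{array}{c|cccc}
\delta&v(f_1),v(f_3),v(f_5)&v(56)&\alpha+\alpha'&v(D)\\\hline
1&1,\,-1,\,0&1&1&-1-n\alpha-n'\alpha'\\
\phi&\phi,\,1,\,-1&-1&-1/\phi&\phi-n\alpha-n'\alpha'
\end{array}
\]
By Cauchy--Schwarz,
\[
\|v_{\rm odd}\|^2\ge v(f_1)^2+v(f_3)^2+v(f_5)^2+\alpha^2+\alpha'^2+v(D)^2/\|D\|^2.
\]
Minimise over $\alpha$ in the three cases of the claim. For $\delta=1$ we obtain the lower bounds $7/2$, $40/11$ and $29/8$. For $\delta=\phi$ we obtain $6.05$, $5.98$ and $5.82$. So $\mu\{1\}\le2/7$ and $\mu\{\phi^2\}\le1/5.8$.

The leaf $L$ of weight 15 gives the null vector $1-f_2+f_4-L$, so $\mu\{0\}\ge1/4$. Lemma \ref{atoms} now requires $8/7+2/5.8\ge3/2$. But the left side is less than $1.49$.
\end{proof}

\begin{prop}
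If $k=5$, then $r\ne3,4$.
\end{prop}

\begin{proof}
The weights at depth 6 are at most 41, and any two in the same graph sum to at most 56.

\emph{Step 1: no vertex of depth $7$ is shared.}
Let $z$ be shared, of weight $e$. A multiple edge needs a parent of weight at least 45, and three parents would need $e\ge15$, which is too large. So $z$ has two parents $d\le d'$, with $d+d'\le\min(6e,56)$. If $d'>15+e$, then (G) gives $e\in\{9,10\}$ and $(d,d')=(24,30)$ or $(25,30)$. This leaves a forbidden weight 17 or 16. So $d=d'=15+e$, and by (G) both graphs have weights $(21,25,25)$, $(19,26,26)$ or $(15,28,28)$. In the first case the child of 21 violates (E). In the others $z$ has weight 11 or 13 and a single child of weight 14 or 22, violating (S).

\emph{Step 2: $r\ne4$.}
If $r=4$, every weight at depth 6 lies in $\{15,18,\dots,23,26\}$, and by (G) each of these vertices has at most one child. By (H) the weights are $(15,18,19,19)$. The graph is then the star with arms of lengths $5,5,5,2,1$. Its $\phi$-eigenvector gives
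\[
\mu\{\phi^2\}^{-1}=3(1+\phi^2)+1+\phi^{-2}=10+\sqrt5,
\]
contradicting Lemma \ref{galois}.

From now on $r=3$. Let $p$ be a heaviest vertex of depth 6, and let $d=|p|$.

\emph{Step 3: enumeration for $d\le30$.}
By (E), the children of a vertex of weight at least 23 do not all have the same other end. With (G), this excludes the weights 23 and 26. It also shows that $24,25,27,28,29$ have children $\{4,5\}$, $\{5,5\}$, $\{6,6\}$, $\{6,7\}$, $\{7,7\}$ respectively, and that 30 has children $\{5,10\}$, $\{6,9\}$, $\{7,8\}$ or $\{5,5,5\}$. The vertices $18,\dots,22$ have single children.

Fifteen triples remain, and the two graphs must have the same weights at depth 7. For the ten triples below, comparing these weights shows that all children of the vertex $c$ have as their other end one vertex of the same weight $c$. This contradicts (E).
\[
\begin{array}{l|l@{\qquad}l|l}
\text{triple}&c&\text{triple}&c\\\hline
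(18,24,29)&29&(20,22,29)&20\\
(18,25,28),\ (19,24,28)&28&(21,25,25)&21\\
(19,25,27),\ (20,24,27)&27&(20,21,30)&20\text{ or }21\\
(22,24,25)&22&(19,22,30)&22
\end{array}
\]
There is one exception: both graphs may have $(19,22,30)$, where 30 has children $7,8$ with other ends $22,30$. We treat this in Step 5.

The other five triples are $(15,27,29)$, $(15,28,28)$, $(21,21,29)$, $(21,22,28)$ and $(22,22,27)$. Each has weights $6,6,7,7$ at depth 7.

No vertex $z$ has ends 28 and 29. Otherwise let $q$ be its end 28, and let $z'$ be the child of $\bar q$ of weight 6. In the graph containing 29, the neighbours of $z$ are 29 and 13. There $z'$ has parent 27 or 21 and children of total weight 9 or 15, none of which can have weight 13. This contradicts (C).

So if 29 occurs, the triples are $(21,21,29)$ and $(22,22,27)$. Let $z,z'$ be the children of 27. One of the cells $(z,z)$, $(z,z')$ of 27 is carried entirely at depth 8, and it has mass 8. In the other graph the children of $z$ have total weight 15. If none were shared, (C) would leave a remainder of 7, contrary to (G). So $z$ and $z'$ have a common child of weight 15, which begins a path $15,3,3$.

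The leaf $t$ of this path has $t\rho$ simple and $tf_3=z+z'$. Since $f_3\bar f_3=\rho^2+f_6$, the object $\bar tt$ contains a summand of $f_6$. This is impossible, as $|\bar tt|=9$.

If 29 does not occur, then neither does 22, by (E). So both triples are $(15,28,28)$. Let $q$ have weight 28, and let $z$ be its child of weight 6. The two children of $\bar q$ have different other ends. For one of them, say $z'$, the cell $(z,z')$ of $q$ is therefore carried entirely at depth 8. Its mass is $54/7$ or $9$. But in the other graph $z$ has a single child, which has weight 8 and is unshared. This contradicts (C).

\emph{Step 4: enumeration for $d\ge31$.}
By (G) and (H), either $p$ has exactly two children, with different other ends, or $d=36$ and its children are $6,6,9$. In the latter case the graph of $p$ has weights $(15,20,36)$. By (G) and (E), the child of 20 has other end 24, 25 or 30, and this end has a further child of weight 4, 5 or 10. There is no such vertex.

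So let $p$ have children $z,z'$ of weights $e,e'$. Call the other end of $z$ \emph{bare} if it has no further child. A bare end has weight $e+15$, and (E) then gives $e\le15d/(90-d)$. An end that is not bare has weight $\frac65(e+15)$ or at least $\frac54(e+15)$.

The two ends are not both bare, since $d-15>30d/(90-d)$. If neither were bare, their weights would sum to more than 56. So we may assume that the end of $z$ is bare and the end of $z'$ is not. If $d\ge35$, then $e'\ge11$, and the two ends again sum to more than 56. Hence $d\le34$.

\emph{Step 5: the remaining cases.}
Let $F$ and $F'$ be the total weights of the children of $z$ and $z'$ in the other graph. The end of $z'$ has weight at most $\min(d,41-e)$, and the third vertex of that graph does not have weight 16 or 17. Together with the exception from Step 3, this leaves the following cases.
\[
\begin{array}{c|cccccccc}
d&30&31&32&32&33&33&34&34\\
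e,e'&7,8&7,9&7,10&8,9&7,11&8,10&8,11&9,10\\\hline
F&20&20&20&25&20&25&25&30\\
F'&18&23,24&28,30&22,23,24&33&27,28,30&33&28\\
6ee'/d&\frac{56}5&\frac{378}{31}&\frac{105}8&\frac{27}2&14&\frac{160}{11}&\frac{264}{17}&\frac{270}{17}
\end{array}
\]
The vertex $p$ is self-dual, and the other ends of $z$ and $z'$ have different weights. So the cell $(z,z')$ of $p$ is carried entirely at depth 8.

No child of $z$ has a double edge to $z$, since $F<4e$. A common child $u$ of $z$ and $z'$ must satisfy (G) with respect to $e+e'$. In addition, $F-|u|$ must be zero or at least $e$, and $F'-|u|$ must be zero or at least $e'$. The first two conditions leave $|u|=20$ in columns 1 and 2, nothing in columns 3 and 5, $|u|=17$ or $25$ in column 4, $|u|=25$ in columns 6 and 7, and $|u|=19$ or $30$ in column 8. Each of these violates the third condition.

By (C), the mass $6ee'/d$ is therefore a sum of weights of children of $z$. It is an integer only in column 5. There it leaves children of total weight $20-14=6$, which is less than $e$.
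\end{proof}

So $k$ is 2 or 3. By Propositions \ref{k2}, \ref{two} and \ref{k3}, one of the principal graphs satisfies the hypothesis of Proposition \ref{recog}. This completes the proof of Theorem \ref{main}.

The statement one would most like is that Temperley--Lieb is the only further standard invariant of index 6 without intermediate subfactors, with no assumption on the depth. We have not proved this, and it would imply that $S_6$ is maximal in $S_6^+$. Our argument depends on finite depth both for the integrality of the weights and for Lemma \ref{galois}. It also says nothing about the indices between $5\frac14$ and $6$. On the other hand, Theorem \ref{super} reduces the finite depth problem at every integer index to graphs that branch by depth 6.

\end{document}
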